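# A Uniform Bound for Integral Points on Semiabelian Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vojta showed that the integral points on a semiabelian variety minus a divisor lie in finitely many translated semiabelian subvarieties that avoid the divisor. This paper bounds the number of translates by $C^{1+r}e^{\epsilon\#S}$, where $r$ is the rank and $C$ depends only on $\epsilon>0$ and on degrees. Integrality is taken on the Néron model. The only hypothesis is that the elliptic factors of the abelian quotient have $S$-integral $j$-invariants. Without it, the same bound holds for translates on which the divisor comes from elliptic curves.

---

Let $k$ be a number field, $S$ a finite set of places of $k$ including the archimedean ones, and $R_S$ the ring of $S$-integers. Let $A$ be a semiabelian variety over $k$, so that over $\bar k$ there is an exact sequence
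$$0\to\mathbb G_m^\mu\to A\xrightarrow{\rho}A_0\to0\tag{0.1}$$
with $A_0$ abelian. We identify an effective divisor $D$ on $A$ with its support. Vojta [V2, Thm. 0.2], extending Faltings [F], proved that the $R_S$-points of any model of $A\setminus D$ lie in finitely many translated semiabelian subvarieties disjoint from $D$. Our purpose is to count these translates uniformly.

A count requires a choice of model. Call $P\in A(k)$ **$S$-integral** with respect to a closed subset $D$ if, in the Néron lft-model of $A$ over $R_S$ [BLR, Ch. 10], the section defined by $P$ does not meet the closure of $D$.

Say that $(A,D)$ has **degree at most $\delta$** if there is an immersion $A\hookrightarrow\mathbb P^\delta_k$ for which the boundary of $A$ and the closures of $A$, of $D$, and of the graph of the group law have degree at most $\delta$. Degrees are summed over components, and the graph is taken in the Segre embedding.

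Our main result is this.

**Theorem 0.2.** *For all $\delta\ge1$ and $\epsilon>0$ there is a constant $C=C(\delta,\epsilon)$ with the following property. Let $D$ be an effective divisor on $A$, with $(A,D)$ of degree at most $\delta$, and let $\Gamma\subseteq A(k)$ be a subgroup of finite rank $r$. Then the points of $\Gamma$ that are $S$-integral with respect to $D$ lie in a union of at most*
$$C^{1+r}e^{\epsilon\#S}$$
*translates $P_i+B_i$, where $P_i\in\Gamma\setminus D$ and $B_i$ is a semiabelian subvariety over $k$, such that:*

*(a) if the elliptic isogeny factors of $A_0$ over $\bar k$ have $j$-invariants integral over $R_S$, then each $P_i+B_i$ is disjoint from $D$;*

*(b) in general, each geometric component of $(D-P_i)\cap B_i$ is a fiber of a homomorphism from $(B_i)_{\bar k}$ onto an elliptic curve whose $j$-invariant is not integral over $R_S$.*

The constant is independent of $k$ and of the heights of $A$ and $D$. Nothing is assumed about the reduction of the torus or of the simple factors of dimension at least two. Vojta's theorem follows from (a): enlarge $S$ until $A$ has good reduction outside $S$ and the given model is the natural one, and let $\Gamma$ be the group of $R_S$-points of the semiabelian scheme.

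Bounds of this kind, exponential in $\#S$, are known for $S$-unit points on tori [ESS], and for elliptic curves with integral $j$-invariant [Si1] or bounded Szpiro ratio [HS]. Further families of elliptic curves are treated in [Am]. For stably integral points in dimensions one and two there are uniform bounds conditional on the Lang–Vojta conjecture [Ab], [AM].

For closed subvarieties, Han, Luo and Yu proved the following, after Gao, Ge and Kühne [GGK] had settled the abelian case.

**Theorem 0.3** ([HLY, Thm. 1.1]). *Let $X$ be a closed subvariety of $A_{\bar k}$ and $\Gamma\subseteq A(\bar k)$ a subgroup of rank $r$. Then $X\cap\Gamma$ is covered by at most $C^{1+r}$ translated semiabelian subvarieties contained in $X$. Here $C$ depends only on $\dim A$ and on the degree of $X$, taken on the $(\mathbb P^1)^\mu$-bundle completing $A$ with respect to the boundary plus the pull-back of an ample class on $A_0$.*

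As in [V2], the open and closed cases combine.

**Theorem 0.4.** *Let $X$ be a closed subvariety of $A$ and $D$ an effective Cartier divisor on $X$, both of degree at most $\delta$ in an immersion as above. Under the hypothesis of Theorem 0.2(a), the points of $X\cap\Gamma$ that are $S$-integral with respect to $D$ lie in at most $C(\delta,\epsilon)^{1+r}e^{\epsilon\#S}$ translated semiabelian subvarieties contained in $X\setminus D$.*

*Proof.* By Lemma 5.2, the translates in Theorem 0.3 can be taken over $k$ and of bounded degree. Apply Theorem 0.2 to each of those not contained in $D$. Integrality passes to them by the Néron mapping property. ∎

One would like the conclusion of (a) with no hypothesis. That statement contains Lang's conjecture on integral points of elliptic curves (Example 1.3), and it is not proved here. The proof gives no value for $C$. It uses two recent preprints: [HLY], and Hultberg's Bogomolov theorem [Hu], stated below as Theorem 4.3.

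Section 1 gives examples. Section 2 sets up heights for a sequence of counterexamples and turns integrality into a local inequality. Section 3 treats points of large height, and Section 4 points of small height. Section 5 completes the proof.

## §1. Three examples

**Example 1.1.** Let $k=\mathbb Q$, $A=\mathbb G_m$ and $D=\{1\}$. A reduced fraction $a/b$ is $S$-integral exactly when $a-b$ is an $S$-unit; it need not itself be an $S$-unit. The points $(j+1)/j$ are integral for $S=\{\infty\}$, so the bound must involve $r$. The points $2,\dots,2^N$ are integral for suitable $S$, so it must involve $\#S$.

**Example 1.2.** No such bound holds for arbitrary models. If $M=\prod_{j\le N}(2^j-1)$, then $2,\dots,2^N$ are all integral points of $\operatorname{Spec}\mathbb Z[\frac12][x^{\pm1},M/(x-1)]$.

**Example 1.3.** Let $A$ be an elliptic curve over $\mathbb Q$ and $D=\{0\}$. The $S$-integral points are the $S$-integral solutions of a minimal Weierstrass equation. A bound $C^{1+r+\#S}$ for their number, with no condition on $j$, is Lang's conjecture.

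## §2. Sequences of semiabelian varieties

We argue with a sequence of counterexamples and an ultrafilter, as proposed by Hrushovski and carried out for the gap principle in [Hu].

Fix a nonprincipal ultrafilter on $\mathbb N$. Objects will depend on a suppressed index $n$, and assertions are made for all $n$ in some set of the ultrafilter. A **constant** is a number independent of $n$. Limits and the symbols $O$, $o$, $\asymp$ refer to the ultrafilter. Thus positive quantities $a,b$ always satisfy one of $a=o(b)$, $a\asymp b$, $b=o(a)$. An estimate valid for every sequence of points in given sets is uniform, as one sees by choosing a nearly worst point for each $n$.

Let $\Omega$ be the ultrapower of $\bar{\mathbb Q}$, and let $\mathbf k\subseteq\Omega$ be the ultraproduct of the number fields $k$. By Łoś's theorem, varieties, morphisms and linear systems over $\Omega$ correspond to sequences of such objects given by boundedly many polynomials of bounded degree. A sequence of semiabelian varieties over $k$ of bounded degree gives one over $\mathbf k$, since the resulting connected commutative group contains no $\mathbb G_a$. Auxiliary objects chosen over $\mathbf k$ or $\Omega$, such as quotients, polarizations and splitting fields, automatically have bounded degree.

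We say that an object **descends** to a subfield $F$ if it is $\Omega$-isomorphic to one defined over $F$. We also use **rigidity**: algebraic subgroups and homomorphisms of semiabelian varieties defined over an algebraically closed $F$ are defined over $F$, because torsion points are dense in every algebraic subgroup.

Let $h$ be the absolute logarithmic height. For $H\ge1$ put
$$K_H=\{x\in\Omega:h(x)=O(H)\},\qquad K_H^\circ=\{x\in\Omega:h(x)=o(H)\},$$
the second only when $H\to\infty$. These are algebraically closed fields. The height of a closed subset of projective space is the sum of the heights of the Chow forms of its components. The subset is defined over $K_H$ (resp. $K_H^\circ$) exactly when its height is $O(H)$ (resp. $o(H)$).

The letter $v$ denotes a place of $\bar{\mathbb Q}$, with completion $\mathbb C_v$. The sign $\int$ denotes integration over $v$, the places above a place $u$ of a number field $k$ having measure $[k_u:\mathbb Q_u]/[k:\mathbb Q]$. Thus $h(x)=\int\log^+|x|_v$.

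**Definition 2.1.** For a subfield $F\subseteq\Omega$, an **$F$-constant** is a finite sum $c(v)=\sum_j\log^+|t_j|_v$ with $t_j\in F$.

Its integral is $O(H)$ if $F\subseteq K_H$, and $o(H)$ if $F\subseteq K_H^\circ$. The standard comparisons of Weil functions and metrics rest on finitely many polynomial identities [BG, §2.2]. For data defined over $F$ they therefore hold up to $F$-constants, at all $v$ and all $\mathbb C_v$-points. The symbols $c(v)$ and $C$ may change from line to line.

Let $A$ have dimension $g$ and be defined over an algebraically closed $F\subseteq\Omega$. Line sheaves on $A_0$ are rigidified at the origin and carry their canonical metrics [BG, §9.5]. These respect tensor products and pull-back by homomorphisms. By Tate's telescoping argument they differ by $F$-constants from metrics defined by generating sections over $F$.

Write $A$ as the fiber product of the complements of the zero sections in $M_1,\dots,M_\mu\in\operatorname{Pic}^0A_0$. The logarithms of the norms of the $\mu$ coordinates give a homomorphism $\tau_v:A(\mathbb C_v)\to\mathbb R^\mu$ [V1, §2]. Let $\bar A$ be the associated $(\mathbb P^1)^\mu$-bundle, with boundary $L_1$. The $\ell^1$-norm $|\tau_v|$ is a Weil function for $L_1$.

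For a line sheaf $N$ on $A_0$, the space $H^0(A,\rho^*N)$ is the direct sum of the weight spaces $H^0(A_0,N\otimes M^{-\chi})$, $\chi\in\mathbb Z^\mu$. A section $\xi$ of weight $\chi$ over $F$ satisfies
$$\log\|\xi(P)\|_v\le\langle\chi,\tau_v(P)\rangle+c(v).\tag{2.2}$$

Let $L_0$ be the cube of a symmetric ample sheaf on $A_0$. Let $V_\chi$ be the weight spaces for $N=L_0$, with bases $\mathcal B_\chi$ over $F$. For an integer $\nu\ge1$, the sheaf $L=\rho^*L_0+\nu L_1$ is very ample on $\bar A$, and $V=H^0(\bar A,L)$ has the basis $\mathcal B=\bigcup_{|\chi|_\infty\le\nu}\mathcal B_\chi$. Up to $F$-constants,
$$\max_{\xi\in\mathcal B_\chi}\log\|\xi\|_v=\langle\chi,\tau_v\rangle,\qquad\max_{\xi\in\mathcal B}\log\|\xi\|_v=\nu|\tau_v|.\tag{2.3}$$

Put $\hat h(P)=\hat h_{L_0}(\rho P)+\int|\tau_v(P)|$. Other choices change $\hat h$ by a bounded factor. For the height $h$ in any projective immersion of $A$ over $F$,
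$$h\le C\hat h+\textstyle\int c,\qquad\hat h\le Ch+\int c.\tag{2.4}$$
Hence $A(F)$ consists of the points with $\hat h=O(H)$ if $F=K_H$, and of those with $\hat h=o(H)$ if $F=K_H^\circ$.

**Lemma 2.5.** *Let $Y$ be a variety over any subfield $F\subseteq\Omega$, and let $t$ be a system of local parameters at a smooth point $P\in Y(F)$.*

*(a) Some affine neighborhood $U$ of $P$ has coordinates $(t,y)$ vanishing at $P$ and satisfying $y=\Phi(t,y)$, where the polynomials $\Phi$ have no terms of degree less than $2$.*

*(b) Given an $F$-constant $c$ and finitely many functions over $F$ regular at $P$, there is an $F$-constant $c'$ with the following property. The local inverse $u(t)$ of $t$ converges for $|t|_v<e^{-c'(v)}$, and there each function differs from its value at $P$ by less than $e^{-c(v)}$.*

*Proof.* Choose $U$ on which $t$ and the functions are regular. Complete $t$ to a set of generators of its ring, and subtract from each new generator its Taylor polynomial of degree one. This gives (a).

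If $c'$ is large compared with the coefficients of $\Phi$, then $y\mapsto\Phi(t,y)$ is a contraction of the polydisc $|y|_v\le|t|_v$, and iteration gives $u(t)$. The functions are polynomials in $(t,y)$, so (b) follows. ∎

**Definition 2.6.** Let $D$ be a divisor on $A$ with finite stabilizer, over an algebraically closed $F$. By [V2, Cor. 5.5 and Lemma 5.9], there is a smooth projective equivariant completion $X$ of $A$, a toric bundle over $A_0$, such that the closure $\bar D$ contains no $A$-orbit, $\bar D$ is big, and $|2\bar D|$ has no base points. Choose generating sections $f_j$ of $\mathcal O(2\bar D)$ with $\operatorname{div}f_0=2\bar D$, and put
$$\lambda_v=\tfrac12\log\max_j|f_j/f_0|_v\ge0.$$

If $F\subseteq K_H$, then bigness and (2.4) give, outside a proper closed subset,
$$C^{-1}\hat h(P)-CH\le\int\lambda_v(P)\le C(\hat h(P)+H).\tag{2.6.1}$$
The upper bound holds for all $P\notin D$. Every regular function $\varphi$ on $A\setminus D$ over $F$ satisfies
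$$\log^+|\varphi(P)|_v\le C\bigl(\lambda_v(P)+|\tau_v(P)|\bigr)+c(v).\tag{2.6.2}$$
Indeed, on a normal completion dominating $X$ and $\bar A$, its poles are bounded by a multiple of the pull-back of $\bar D+L_1$.

In the next statement, the point is that $c$ does not depend on the height of $A'$.

**Proposition 2.7.** *Let $(A,D)$ be defined over $F\subseteq\mathbf k$, with $D$ of finite stabilizer, and define $\lambda_v$ over $\bar F$. Let $\phi:A'\to A$ be a surjective homomorphism of semiabelian varieties over $\mathbf k$ with connected kernel. Then there is an $\bar F$-constant $c$ such that $\lambda_v(\phi P)\le c(v)$ whenever $P\in A'(k)$ is $S$-integral with respect to $\phi^{-1}D$ and $v$ does not lie over $S$.*

*Proof.* Apply Lemma 2.5 at the origin of $A$. Fix $v$, let $R_v\subset k$ be its valuation ring, and choose $\gamma\in k$ with $|\gamma|_v^{-1}=\max(1,|\Phi|_v)$. Let $\mathcal U$ be the closure of $U$ in the affine space over $R_v$ with coordinates $(t/\gamma,y/\gamma)$.

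In these coordinates the equations $y=\Phi(t,y)$ are integral. They define a scheme that contains $\mathcal U$ and is smooth of relative dimension $g$ at the closed point $o$ of the zero section. By dimension it coincides with $\mathcal U$ near $o$. Let $\mathcal O$ be the local ring at $o$, and put $\mathcal O_k=\mathcal O\otimes_{R_v}k$.

We claim that, for a constant $N$ independent of $v$, the map $[N]:\operatorname{Spec}\mathcal O_k\to A$ lifts to $A'$. Let $T$ be the toric part of $\ker\phi$. The kernel of $A'/T\to A$ is abelian, so Poincaré reducibility in the abelian quotient of $A'/T$ gives a homomorphism $\psi:A\to A'/T$ lifting some $[N_1]$.

Let $k'/k$ be a Galois extension of bounded degree splitting $T$, and let $R'_v$ be the integral closure of $R_v$ in $k'$. The ring $\mathcal O\otimes R_v'$ is regular and semilocal, so its localization $\mathcal O_k\otimes k'$ has trivial Picard group. Hence $\psi$ lifts over that ring through the $T$-torsor $A'\to A'/T$. The sum of the conjugates of a lift proves the claim, with $N=N_1[k':k]$.

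Let $\eta$ be the resulting lift, translated so that $\eta(0)=0$. By the Néron property it extends to a morphism from a smooth neighborhood of $o$ to the Néron model of $A'$. For a suitable $F$-constant $c'$ and all $|t|_v<e^{-c'(v)}$, the point $u(t)$ reduces to $o$. Then $P+\eta(u(t))$ has the same reduction as $P$, and so
$$\phi(P)+Nu(t)\notin D.\tag{2.7.1}$$

Cover $X$ by finitely many affine open sets $X_j$ on which $\bar D$ has an equation $g_j$. The function $g_j(x+Nu)$ is regular near $X_j\times\{0\}$ in $X_j\times U$. So there are regular functions $p,q$ on $X_j\times U$, with $q(x,0)=1$, such that wherever $q\neq0$ we have $x+Nu\in X_j$ and $g_j(x+Nu)=p/q$. Expand $p(x,u(t))=\sum p_\alpha(x)t^\alpha$. Since $\bar D$ contains no orbit, finitely many $p_\alpha$ generate the unit ideal.

For some $j$, the point $x=\phi(P)$ lies in $X_j$ with coordinates at most $e^{c(v)}$. After enlarging $c'$, the function $q(x,u(t))$ has no zero on the polydisc, and by (2.7.1) neither has $p(x,u(t))$. As $v$ is nonarchimedean, this forces
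$$|p_\alpha(x)|_v\le e^{|\alpha|c'(v)}|g_j(x)|_v$$
for all $\alpha$. Since finitely many $p_\alpha$ generate the unit ideal, $-\log|g_j(x)|_v$ is at most an $\bar F$-constant. ∎

We next choose the scale $H$.

**Lemma 2.8.** *Let $A$ and $D$ be defined over $\mathbf k$, and let $\Gamma\subseteq A(k)$ be a subgroup. After translating $D$ by a point of $\Gamma$, there is an $H\ge1$ such that:*

*(1) $(A,D)$ is $\mathbf k$-isomorphic to a pair defined over $\mathbf k\cap K_H$;*

*(2) if $H\to\infty$ and the points of $A(\mathbf k)$ with $\hat h=o(H)$ are Zariski-dense, then there is no $Q\in\Gamma$ for which $(A,D-Q)$ descends to $K_H^\circ$.*

*Proof.* Choose $L_0$ over $\mathbf k$, and a finite Galois-stable set of weights containing $0$ and a basis. The sum of the corresponding $V_\chi$ is defined over $\mathbf k$ and gives an immersion $A\hookrightarrow\mathbb P^N$.

For each choice of projective coordinates over $k$ and each $Q\in\Gamma$, add the heights of the boundary of $A$ and of the closures of $A$, $D-Q$ and the graph of the group law. Make choices for which this sum is within $1$ of its infimum, and let $H$ be $1$ plus the sum. The four sets are defined over both $\mathbf k$ and $K_H$, hence over the intersection. This is (1).

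Suppose that $(A,D-Q)$ descends as in (2). The symmetric sheaf $L_0$ descends too, since the Néron–Severi group and the $2$-torsion of the Picard variety do not change under extension of an algebraically closed field. Hence the linear system descends.

Choose $N+2$ points of $A(\mathbf k)$ with $\hat h=o(H)$ in general position in $\mathbb P^N$. They are $K_H^\circ$-rational by (2.4). The coordinates in which they form the standard frame are therefore rational both over $\mathbf k$ and for the $K_H^\circ$-structure. In these coordinates the four heights are $o(H)$, contrary to the choice of $H$. ∎

## §3. An approximation theorem

In this section $A$ is defined over $K=K_H$. The method is that of [F] and [V2, §3]. What is needed beyond those papers is an estimate integrated over all places and uniform in $A$.

**Definition 3.1.** Points $P_1,\dots,P_m\in A(\Omega)$ form a **chain** with scales $h_1,\dots,h_m$ if $H=o(h_1)$, $h_i=o(h_{i+1})$, $\hat h(P_i)=O(h_i)$, and, with $\beta(v)=\tau_v(P_1)/h_1$,
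$$\hat h_{L_0}\bigl(h_i^{-1/2}\rho P_i-h_1^{-1/2}\rho P_1\bigr)=o(1),\qquad\int\bigl|\tau_v(P_i)/h_i-\beta(v)\bigr|=o(1).$$

We use Faltings' product theorem in the following form.

**Theorem 3.2** ([F, §3], [E]). *Given $m\ge2$, $g_1,\dots,g_m\geq1$ and $\eta>0$, there is a $C$ with the following property. Let $Q\ne0$ be a multihomogeneous polynomial over $\bar{\mathbb Q}$ on $\prod\mathbb P^{g_i}$, of multidegree $(d_i)$ with $d_i/d_{i+1}\ge C$. Suppose $Q$ has index at least $\eta$ at $(p_1,\dots,p_m)$ with respect to $(d_i)$. Then some $p_i$ lies in a proper subvariety $Z\subset\mathbb P^{g_i}$ with $\deg Z\le C$ and $d_ih(Z)\le C(d_1+h(Q))$.*

**Proposition 3.3.** *Let $P_1,\dots,P_m$ be a chain with $m>g$. Let $f\in H^0(A,\rho^*N)$ be defined over $K$ and nonzero at every $P_i$, and put*
$$\ell_f(v)=\min_i\frac{-\log\|f(P_i)\|_v}{h_i}.$$
*Then for every $\epsilon>0$ there is a constant $C$ such that $\int(\ell_f-C|\beta|)^+\le\epsilon$.*

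*Proof.* Replace $L_0$ by a multiple, and multiply $f$ by a section of $L_0\otimes N^{-1}$ over $K$ that is nonzero at every $\rho P_i$. This lowers $\ell_f$ by at most $c(v)/h_1$. So, taking $\nu$ large, we may assume $f\in V$.

Choose $\Lambda$ with $h_m=o(\Lambda)$, and let $s_i=\lfloor\sqrt{\Lambda/h_i}\rfloor$. Changing the scales by factors $1+o(1)$, we may assume $s_i^2h_i=\Lambda$. This is harmless, because $\int|\log\|f(P_i)\|_v|=O(h_i)$.

Let $F_i=K^\circ_{h_i}\supseteq K$. Let $Y_i\subseteq\bar A$ be the smallest closed subvariety over $F_i$ containing $P_i$, and let $g_i=\dim Y_i$. If some $g_i=0$, then $\int|\log\|f(P_i)\|_v|=o(h_i)$ and we are done. So assume all $g_i\ge1$. Put $Y=\prod Y_i$ and $P=(P_1,\dots,P_m)$.

Let $b$ and $l$ be positive integer constants, and write $C_0$ for constants independent of both. The integer $d$ is taken sufficiently large for each $n$. An **error term** is a function $\varepsilon(v)\ge0$ with $\int\varepsilon=o(d\Lambda)$. Examples are $ds_i^2c(v)$ for an $F_i$-constant $c$, and any $K_{h_m}$-constant.

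*Step 1: a space of sections.* On $A^m$, let $W_1$ be spanned by the monomials of degree $s_1^2$ in $\mathcal B$, evaluated at $x_1$. For $i\ge2$, let $W_i$ be spanned by the products
$$\mathfrak m(x_i)\cdot\theta(s_{i-1}x_{i-1}-s_ix_i)^l\cdot\xi(x_{i-1})^{s_{i-1}^2}\,\xi'(x_i)^{s_i^2}.$$
Here $\mathfrak m$ is a monomial of degree $s_i^2$ in $\mathcal B$, $\theta\in\mathcal B_0$, $\xi\in\mathcal B_{-\chi}$, $\xi'\in\mathcal B_\chi$, and $|\chi|_\infty\le\nu l$.

Let $W$ be the restriction of $(W_1\cdots W_m)^d$ to $Y\cap A^m$. Its elements are sections of $d\mathcal M$, where
$$\mathcal M=l\sum_{i\ge2}(s_{i-1}\mathrm{pr}_{i-1}-s_i\mathrm{pr}_i)^*\rho^*L_0+\sum_i(1+\kappa_i)s_i^2\,\mathrm{pr}_i^*\rho^*L_0,$$
with $\kappa_1=\kappa_m=1$ and $\kappa_i=2$ otherwise. By Definition 3.1,
$$h_{\mathcal M}(P)\le C_0\Lambda.\tag{3.3.1}$$
By (2.2), each of the products $\Psi$ spanning $W$ satisfies
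$$\log\|\Psi(x)\|_v\le\nu d\sum_is_i^2|\tau_v(x_i)|+\nu ld\sum_{i\ge2}\bigl|s_{i-1}^2\tau_v(x_{i-1})-s_i^2\tau_v(x_i)\bigr|+\varepsilon(v).\tag{3.3.2}$$

For $i\ge2$, setting $x_{i-1}=P_{i-1}$ turns $W_i$ into a very ample linear system on $\bar A$, of numerical class $s_i^2((l+1)L+\rho^*L_0)$. So $W_i^d$ has at least $(lds_i^2)^{g_i}/g_i!$ elements that are independent on $\{P_{i-1}\}\times Y_i$. They remain independent on $\{x_{i-1}\}\times Y_i$ for general $x_{i-1}\in Y_{i-1}$. Likewise, $W_1^d$ has at least $(ds_1^2)^{g_1}/g_1!$ elements independent on $Y_1$. The products of these elements are independent on $Y$, as one sees by eliminating the last variable first. Therefore
$$\dim W\ge C_0^{-1}l^{-g_1}\prod_i(lds_i^2)^{g_i}.\tag{3.3.3}$$

*Step 2: the auxiliary section.* Let $\sigma$ run over the sections
$$\prod_{i\ge2}\theta_i(s_{i-1}x_{i-1}+s_ix_i)^{ld},\qquad\theta_i\in\mathcal B_0.$$
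Put $d_i=(1+\kappa_i+2l\kappa_i)ds_i^2\le7lds_i^2$. For $\gamma\in W$, the parallelogram law makes $\gamma\sigma$ a section of $\sum d_i\mathrm{pr}_i^*\rho^*L_0$. Its weights in $x_i$ have sup norm at most $\nu d_i$, so it extends to a section of $\sum d_i\mathrm{pr}_i^*L$ on $Y$.

Choose $z_{i0}=f,z_{i1},\dots,z_{ig_i}\in V\otimes F_i$ with no common zero on $Y_i$. They define a finite map $Y_i\to\mathbb P^{g_i}$, and a metric $\|\xi\|'=|\xi|/\max_j|z_{ij}|$ on $L|_{Y_i}$. By (2.3), up to an $F_i$-constant,
$$\log\|\xi\|'_v=\log\|\xi\|_v-\nu|\tau_v|.\tag{3.3.4}$$

Following [B], we expand in a basis for these projections. Choose homogeneous elements $\omega_{ij}$ of the homogeneous coordinate ring of $Y_i$ that form a basis of its fraction field over $F_i(z_i)$. Let $\omega_{ij}^*$ be the dual basis for the trace. Put $\omega_{\mathbf j}=\prod_i\omega_{ij_i}$, and define $\omega_{\mathbf j}^*$ likewise. Then
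$$\gamma\sigma=\sum_{\mathbf j}Q_{\sigma,\mathbf j}(z)\,\omega_{\mathbf j}^*,\qquad Q_{\sigma,\mathbf j}=\operatorname{Tr}(\gamma\sigma\omega_{\mathbf j}).\tag{3.3.5}$$
Each $Q_{\sigma,\mathbf j}$ is a polynomial, homogeneous of degree $d_i+O(1)$ in $z_i$.

We require that every monomial occurring in any $Q_{\sigma,\mathbf j}$ be divisible by $z_{i0}^{bds_i^2}$ for some $i$. This imposes at most
$$C_0\prod_i(bds_i^2)(lds_i^2)^{g_i-1}\le C_0b^ml^{g_1-m}\dim W$$
linear conditions on $\gamma$, by (3.3.3). Since $m>g_1$, we can fix $l$, depending on $b$, so that this is at most $\frac12\dim W$.

For the products $\Psi$, (2.2) and (3.3.4) give $\|\Psi\sigma\|'_v\le e^{\varepsilon(v)}$ on $Y$. The corresponding traces are thus at most $e^{\varepsilon(v)}$ on the unit polydisc, and so are their coefficients.

Apply Siegel's lemma [BG, Cor. 2.9.9] in a basis of $W$ chosen among the $\Psi$. The number field involved does not depend on $d$. We obtain a solution $\gamma\ne0$ whose coefficient vector has height $o(d\Lambda)$. Scale it so that one coefficient is $1$. Then $\gamma$ satisfies (3.3.2), and both $\|\gamma\sigma\|_v'$ and the coefficients of the $Q_{\sigma,\mathbf j}$ are at most $e^{\varepsilon(v)}$.

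*Step 3: the index at $P$.* The point $P_i$ is generic on $Y_i$ over $F_i$. So the functions $z_{ij}/z_{i0}$, $j\geq1$, minus their values at $P_i$, form a system $t_i$ of local parameters. Among the monomials $t^\alpha$ occurring in the expansion of $\gamma$ at $P$, choose one that minimizes $\iota=\sum|\alpha_i|/d_i$. By minimality, its coefficient is a well-defined nonzero element $\gamma_\alpha$ of the fiber of $d\mathcal M$ at $P$.

Take $\sigma$ nonzero at $P$. The norm of $\gamma\sigma$ is a nonzero polynomial in $z$ of height $o(d\Lambda)$ and multidegree $(\Delta d_i)$, where $\Delta=\prod\deg Y_i$. It is divisible by $\gamma$ in the local ring at $P$, so its index is at least $\iota/\Delta$.

If $\iota$ were not $o(1)$, Theorem 3.2 would put the image of some $P_i$ in a proper subvariety of bounded degree and height $o(d\Lambda/d_i)=o(h_i)$. That subvariety would be defined over $F_i$, which is impossible. Hence
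$$\sum_i|\alpha_i|h_i=o(d\Lambda).\tag{3.3.6}$$

*Step 4: the product formula.* Lemma 2.5 gives $K_{h_i}$-constants $c_i$ such that the polydiscs $|t_i|_v<e^{-c_i(v)}$ lie in $Y_i\cap A$ and have two further properties.

* Ratios of those elements of $\mathcal B\cup\{f\}$ that are nonzero on $Y_i$, and the dehomogenized $\omega_{ij}^*$, keep their absolute values at $P_i$ up to a factor $\max(1,|2|_v)$. By (2.3), $\tau_v$ and $\log\|f\|_v$ then vary by at most a $K$-constant.
* The point $\rho(x_i)$ stays within $e^{-c(v)}$ of $\rho(P_i)$, for a $K$-constant $c$ as large as we please.

Let $U_v$ be the product of these polydiscs. On $U_v$, (3.3.2) and Definition 3.1 give
$$\log\|\gamma\|_v\le\nu md\Lambda|\beta|+\varepsilon.$$
At any point of $U_v$, some $\sigma$ has norm at least $e^{-\varepsilon}$, by (2.3). Using (3.3.5), the divisibility condition, the inequality $\|f\|'\le1$, and (3.3.4), we also get
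$$\log\|\gamma\|_v\le7\nu mld\Lambda|\beta|-bd\Lambda\ell_f+\varepsilon.$$
With $C=7\nu ml$, the two bounds combine to
$$\log\|\gamma\|_v\le\nu md\Lambda|\beta|-bd\Lambda(\ell_f-C|\beta|)^++\varepsilon.\tag{3.3.7}$$

By the theorem of the cube, $\mathcal M$ is isometric to an integer combination of the sheaves $\mathrm{pr}_i^*\rho^*L_0$ and $(\mathrm{pr}_{i-1}+\mathrm{pr}_i)^*\rho^*L_0$, with coefficients $O(s_1^2)$. By the second property above, each of these has a generator on $U_v$ whose log norm is bounded in absolute value by a $K$-constant. So $d\mathcal M$ has a generator whose log norm is bounded in absolute value by an error term.

Cauchy's inequality now bounds $\log\|\gamma_\alpha\|_v$ by the right side of (3.3.7) plus $\sum|\alpha_i|c_i(v)$. This sum is an error term by (3.3.6). Integrating, and using the product formula and (3.3.1), we find
$$-C_0d\Lambda\le\int\log\|\gamma_\alpha\|_v\le C_0d\Lambda-bd\Lambda\int(\ell_f-C|\beta|)^++o(d\Lambda).$$
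It remains to take $b>3C_0/\epsilon$. ∎

The term $C|\beta|$ is removed by projecting to boundary orbits, as in [V2, §4].

**Theorem 3.4.** *Let $D$ and $\lambda_v$ be as in Definition 2.6, over $K$. There is a proper closed subset $Z\subset A$ such that every chain $P_1,\dots,P_{g+1}$ outside $Z$ satisfies*
$$\int\min_i\frac{\lambda_v(P_i)}{h_i}=o(1).$$

*Proof.* Each maximal cone of the fan of $X$ gives an open subset of $X$. In suitable coordinates on the torus, this subset is the total space of $\bigoplus M_j$. Let $E$ be the set of $v$ for which all $\beta_j(v)\le0$ in those coordinates. These finitely many sets cover all places, so it suffices to integrate over one of them.

On the total space, $\bar D$ is the divisor of a section $f$ of some $\rho^*N$, all of whose weights are nonnegative. For $J\subseteq\{1,\dots,\mu\}$, let $f_J$ be the sum of the components of $f$ with $\chi_j=0$ for all $j\in J$. This is a section on $A/\mathbb G_m^J$, and it is nonzero because $\bar D$ contains no orbit. Let $Z$ contain the zeros of all the $f_J$, for all cones.

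Write $\tau^+=\sum_j\max(\tau_j,0)$. Apply (2.2) to $f-f_J$, and to $f^2$ times each of the functions that define $\lambda_v$. This gives
$$\log\|f-f_J\|_v\le\max_{j\in J}\tau_{j,v}+C\tau_v^++c(v),\qquad\log\|f\|_v\le-\lambda_v+C\tau^+_v+c(v).$$
Also $\int_E\tau_v^+(P_i)/h_i=o(1)$. Put
$$u_J=\min\Bigl(\min_i\lambda_v(P_i)/h_i,\ \min_{j\in J}|\beta_j|\Bigr).$$
It follows that $\int_E(u_J-\ell_{f_J})^+=o(1)$. For any $\epsilon>0$, Proposition 3.3 on $A/\mathbb G_m^J$ therefore gives a $C\ge1$ for which the first term on the right of
$$u_J\le\Bigl(u_J-C\sum_{j\notin J}|\beta_j|\Bigr)^++C\sum_{j\notin J}u_{J\cup\{j\}}$$
has integral at most $\epsilon+o(1)$ over $E$. By descending induction on $J$, $\int_Eu_J=o(1)$. The case $J=\emptyset$ is the theorem. ∎

## §4. Points of small height

Through Theorem 4.3, assume $H\to\infty$ and write $K=K_H$. The first lemma is a uniform form of one of Zhang's inequalities; compare [Hu].

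**Lemma 4.1.** *Let $Z\subseteq\mathbb P^N$ be a closed subvariety of dimension $g$ over $K$, and let $0\le B=O(H)$. If the points with $h(P)\le B+o(H)$ are dense in $Z$, then $h(Z)\le(g+1)(\deg Z)B+o(H)$.*

*Proof.* Let $p$ be the Hilbert polynomial of $Z$. Let $\pi$ be the universal family over the corresponding Hilbert scheme, which is a fixed projective scheme over $\mathbb Q$. By [KM, Thm. 4], for large $m$,
$$\det\pi_*\mathcal O(m)\cong\bigotimes_{i=0}^{g+1}\mathcal L_i^{\otimes\binom mi},$$
where $\mathcal L_{g+1}$ is the Chow line sheaf. The heights of $Z$ relative to the $\mathcal L_i$ are $O(H)$. So the $m$th Hilbert point of $Z$ has height at least $\binom m{g+1}h(Z)-Cm^gH-O(1)$, with $C$ independent of $m$.

Choose $p(m)$ of the given points that impose independent conditions on forms of degree $m$. The coordinates of the Hilbert point are the maximal minors of their evaluation matrix. Its height is therefore at most $mp(m)B+o(H)$. Divide by $\binom m{g+1}$, and let the constant $m$ grow. ∎

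That small integral points should force the height of $D$ to vanish is the idea of [BIR] and [dJLS]. We use the variational argument of [SUZ], and handle the toric part by isogenies, in the spirit of [K].

**Proposition 4.2.** *Let $D\subset A$ be an irreducible divisor over $K$ with finite stabilizer. Let $w\ge0$ be a compactly supported function of $v$ with $\int w=O(H)$. Suppose there is a Zariski-dense set of points $P\notin D$ satisfying*
$$\hat h(P)=o(H),\qquad\int(\lambda_v(P)-w(v))^+=o(H).$$
*Then for every $\eta>0$, the points of $D(K)$ with $\hat h\le\eta H$ are dense in $D$.*

*Proof.* The functions $\log|\gamma|_v$, $\gamma\in\bar{\mathbb Q}^*$, are dense among the $L^1$ functions of integral zero [AV, Thm. 1]. So we can choose $\gamma$ with $\int|\log^+|\gamma|_v-2w|\le1$. Then $b=h(\gamma)$ is $O(H)$.

On $X$, metrize $N=\mathcal O(2\bar D)$ by the generating sections $f_j$ together with $\gamma f_0$. Then
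$$-\log\|f_0\|_v=\max(\log^+|\gamma|_v,\,2\lambda_v),$$
so the given points have $h_{\bar N}(P)=b+o(H)$.

Take a very ample $L=\rho^*L_0+L_X$ on $X$, with $L_X$ supported on the boundary, and metrize it by a basis over $K$. Let $t\ge2$ be an integer constant, $q=t^2$, and $\bar L_q=[q]^*\bar L$. Then
$$L_q=qL+(q^2-q)\rho^*L_0.\tag{4.2.1}$$
Below, $C$ is independent of $t$. By (2.4), the given points have $h_{\bar L_q}(P)=h_{\bar L}(qP)\le CH$.

The metrized sheaf $\bar Q=\bar L_q+t\bar N$ is the pull-back of $\mathcal O(1)$ under a finite morphism over $K$. Apply Lemma 4.1 to the image. Chow heights agree up to $O(1)$ with the arithmetic intersection numbers of [Z], so
$$\bar Q^{g+1}\le(g+1)(Q^g)(tb+CH).$$
Both $\bar L_q$ and $\bar N$ are pull-backs of $\mathcal O(1)$ with its standard metric, so their mixed intersection numbers are nonnegative. Using the section $f_0$, we get
$$\bar Q^{g+1}\ge(g+1)t\,\bar L_q^g\bar N\ge(g+1)t\Bigl(2(\bar L_q|_{\bar D})^g+b(L_q^g)\Bigr).$$
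By (4.2.1), $(C/q)L_q-N$ is nef, whence $(Q^g)\le(1+C/t)^g(L_q^g)$. Together these give
$$(\bar L_q|_{\bar D})^g\le C(L_q^g)H/t.$$

Since $h_{\bar L_q}\ge0$, Zhang's theorem [Z, Thm. 1.10] bounds the essential minimum on $\bar D$ by $(\bar L_q|_{\bar D})^g/(L_q^{g-1}\bar D)$.

Let $\kappa=1$ if $\mu>0$, and $\kappa=2$ if $\mu=0$. We claim that $(L_q^g)\le Cq^\kappa(L_q^{g-1}\bar D)$. This is clear if $\mu=0$. If $\mu>0$, then $D$ dominates $A_0$, since its stabilizer is finite. With $a=\dim A_0$, (4.2.1) then gives $(L_q^{g-1}\bar D)\ge q^{\mu-1}(q^2-q)^a$ and $(L_q^g)\le Cq^{\mu+2a}$, as required.

Thus a dense set of $x\in D$ has $h_{\bar L}(qx)\le Cq^\kappa H/t$. Since $\hat h(qx)\ge q^\kappa\hat h(x)$, (2.4) gives $\hat h(x)\le CH/t$. Take $t$ large. ∎

With the height $\lim h/H$, the field $K$ is a globally valued field with constant field $K_H^\circ$. For it, the Bogomolov conjecture reads as follows.

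**Theorem 4.3** ([Hu, Thms. 1 and 2]). *Let $Y\subseteq A$ be a closed subvariety over $K$ with trivial stabilizer. Suppose that for every $\eta>0$ the points of $Y(K)$ with $\hat h\le\eta H$ are dense. Then $Y=\psi(Y')+x$, where $Y'$ is a subvariety of a semiabelian variety $A'$, both defined over $K_H^\circ$, $\psi:A'_K\to A$ is a homomorphism, and $\hat h(x)=o(H)$.*

In [Hu] the point $x$ may lie in an extension of $K$. Here it is determined by $Y$ and $\psi(Y')$, hence is $K$-rational.

If $Y$ is a divisor and $g\ge2$, then $Y$ lies in no translate of a proper subgroup, so $\psi$ is onto. In that case rigidity and (2.4) show that $(A,Y)$ descends to $K_H^\circ$.

Two cases remain: elliptic curves, and bounded $H$. The first is treated by the averaging argument of [HS] and [Da].

**Lemma 4.4.** *For every $\epsilon>0$ there is a $C$ with the following property. Let $E/k$ be an elliptic curve with $j\in R_S$ and $h(j)\ge C$. Then a subset of $E(k)$ whose differences have canonical height at most $h(j)/C$ has at most $Ce^{\epsilon\#S}$ elements.*

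*Proof.* Let $B_2$ be the periodic second Bernoulli function. The formulas in [Si2, VI.3–4] give, for each place $u$ of $k$, a homomorphism $t_u:E(k)\to\mathbb R/\mathbb Z$ such that the local canonical height is at least
$$\tfrac12B_2(t_u(P))\log^+|j|_u-C_0\log^+|2|_u,$$
with $C_0$ absolute.

Let $\theta=\min(1,\epsilon/\log12)$. Some set of $\lceil\theta\#S\rceil$ places contributes at least $\theta h(j)$ to $h(j)$. Let $N=1+\lceil4/\theta\rceil$. Among more than $12Ne^{\epsilon\#S}$ points there are $N$ whose values $t_u$ lie within $1/12$ of each other at each of these places. There, $B_2\ge1/12$ on their differences.

At any other place, $B_2$ has average at least $-1/(6(N-1))$ over the differences of distinct points, because its Fourier coefficients are nonnegative. So the average canonical height of a difference is at least $\theta h(j)/48-C_0$. This is impossible for large $C$. ∎

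**Lemma 4.5.** *Let $A\ne0$ be defined over $\mathbf k\cap K_1$, and suppose $\hat h=o(1)$ on a set $\Sigma\subseteq A(k)$. Then for every $\epsilon>0$, $\Sigma$ lies in $O(e^{\epsilon[k:\mathbb Q]})$ proper closed subsets of bounded degree.*

*Proof.* After an extension of $k$ of bounded degree, the embedding $\bar A\subseteq\mathbb P(V)$ is defined over $F=\mathbf k\cap K_1$. Let $q,d$ be integer constants, and write $C_0$ for constants that depend only on this embedding.

Consider the products of a monomial of degree $d$ in the coordinates of $x$ and one of degree $d$ in those of $qx$. Let $\Psi_1,\dots,\Psi_N$ be a maximal independent set of them. The system $V\cdot[q]^*V$ is very ample, and $[q]^*L-qL$ is nef. So for large $d$ we have $N\ge(qd)^g/g!$ and $\log N\le d$.

At any point, vanishing to order $j$ is at most $j^g$ conditions. Hence $\Delta=\det(\Psi_i(x_j))$ vanishes along the diagonal of $\bar A^N$ to some order $\omega\ge Nqd/C_0$. In the metrics given by the coordinates we therefore have both
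$$\log\|\Delta\|_v\le\log^+|N!|_v\qquad\text{and}\qquad\log\|\Delta\|_v\le\omega\log\max_j\operatorname{dist}_v(x_1,x_j)+c(v),$$
where $c$ is an $F$-constant.

Fix $0<\eta\le1$. Take a constant $T\ge2+4\int c$, and put $\theta=\eta/T$. At least half of the archimedean places, by measure, have $c(v)\le T/2$. Among them choose at most $\theta[k:\mathbb Q]+1$ places of $k$ with total measure at least $\theta$. Divide $\Sigma$ into $O(e^{C_0\eta[k:\mathbb Q]})$ classes, each of diameter at most $e^{-T}$ at these places.

On $\Sigma$ we have $h(P)+h(qP)\le C_0$. If $\Delta$ is nonzero on some $N$ points of one class, the product formula gives
$$-C_0dN\le dN-\theta\omega T/2,$$
so that $\eta q\le C_0$. Choose first $\eta$ small in terms of $\epsilon$, then $q$ violating this inequality, and then $d$ and $T$. Now $\Delta$ vanishes on each class, so each class lies in the zero set of a nontrivial combination of the $\Psi_i$. ∎

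## §5. Proof of Theorem 0.2

Call a geometric component of $D$ **exceptional** if it is a fiber of a homomorphism onto an elliptic curve whose $j$-invariant is not integral over $R_S$.

**Proposition 5.1.** *In the situation of Theorem 0.2, suppose some component of $D$ is not exceptional. Then the $S$-integral points of $\Gamma$ lie in at most $C^{1+r}e^{2\epsilon\#S}$ proper closed subsets of $A_{\bar k}$ of degree at most $C$, where $C=C(\delta,\epsilon)$.*

*Proof.* Suppose not, and take for each $n$ a counterexample with $C=n$. Let $\Sigma$ be its set of integral points.

Call a set **thin** if, for some constant $C$, it lies in $C^{1+r}e^{\epsilon\#S}$ proper closed subsets of degree at most $C$. A set that is not thin is Zariski-dense over $\Omega$. If such a set is divided into at most $t^{1+r}$ parts, with $t$ bounded or tending to infinity slowly enough, then one part is not thin.

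*Reductions.* Replace $D$ by the union of the conjugates over $k$ of one nonexceptional component. Divide $A$ by the identity component of the stabilizer of $D$, and replace $D$, $\Gamma$ and $\Sigma$ by their images. Translate $D$ and $\Sigma$ as in Lemma 2.8, and let $H$ be the scale given there. Coverings pull back, so $\Sigma$ still has no covering of the required kind.

Now $D$ has finite stabilizer. By Proposition 2.7, there is a $K_H$-constant $c$ with $\lambda_v\le c(v)$ on $\Sigma$ for all $v$ not over $S$.

Let $k'/k$ be an extension of bounded degree over which $\lambda_v$ and the components of $D$ are defined. Let $S'$ be the set of its places over $S$, and put $s=\#S'$. Write $h^*(P)=H+\hat h(P)$.

*The places in $S$.* For $u\in S'$ put $y_u(P)=h^*(P)^{-1}\int_{v\mid u}\lambda_v(P)$. By (2.6.1), $\sum_uy_u(P)\le C_1$ for a constant $C_1$.

Fix $\theta>0$, and classify the points by the integers $n_u=\lfloor\theta sy_u(P)/C_1\rfloor$. Their sum is at most $\theta s$, so the number of classes is at most
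$$\binom{s+\lfloor\theta s\rfloor}{s}\le\bigl(e(1+1/\theta)\bigr)^{\theta s}.$$
For small $\theta$ this is at most $e^{\epsilon\#S}$. Some class is therefore not thin; replace $\Sigma$ by it.

On this class $y_u\le C_1(n_u+1)/(\theta s)$, and these bounds add up to at most $C_1(1+1/\theta)$. Together with the bound outside $S$, this gives one compactly supported function $w$ such that
$$\lambda_v(P)\le w(v)\,h^*(P)\quad\text{for all $P\in\Sigma$ and all $v$},\qquad\int w=O(1).\tag{5.1.1}$$

*The number of scales.* Remove from $\Sigma$ the closed subsets of (2.6.1) and Theorem 3.4. On $\Gamma\otimes\mathbb R$ we have the seminorms $\hat h_{L_0}(\rho P)^{1/2}$ and $\int|\tau_v(P)|$. The vectors $h^*(P)^{-1/2}P$ and $h^*(P)^{-1}P$ lie in their respective unit balls, and each unit ball is covered by $(1+2t)^r$ balls of radius $1/t$. Let $t\to\infty$ slowly and pass to a part that is not thin. Then any $P_1,\dots,P_N\in\Sigma$ with
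$$H=o(h^*(P_1)),\qquad h^*(P_i)=o(h^*(P_{i+1}))\tag{5.1.2}$$
form a chain with scales $h^*(P_i)$.

For such points put $\ell_i=\lambda_v(P_i)/h^*(P_i)$. Ordering these numbers at each place and using (5.1.1) gives
$$\sum_{i=1}^N\ell_i\le gw+\sum_{\#I=g+1}\ \min_{i\in I}\ell_i.$$
Integrate. By (2.6.1) and Theorem 3.4, $N/C\le g\int w+o(1)$. So $N$ is bounded.

Take a list (5.1.2) of maximal length, possibly empty. For every $P\in\Sigma$, $h^*(P)$ is comparable to $H$ or to one of the $h^*(P_i)$, since otherwise $P$ could be inserted in the list. Passing to a part, we may assume that $h^*\asymp H'$ on $\Sigma$ for a single $H'\ge H$. After one more covering by small balls, we may also assume that, for some $P_0\in\Sigma$,
$$\hat h(P-P_0)=o(H')\qquad(P\in\Sigma).\tag{5.1.3}$$

If $H'$ is bounded, Lemma 4.5 shows that $\Sigma$ is thin, since $[k:\mathbb Q]\le2\#S$. Hence $H'\to\infty$. Write $K^\circ=K_{H'}^\circ$.

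*Descent.* Let $D_i$ be a geometric component of $D$, and let $\phi_i:A\to A_i$ be the quotient by its full stabilizer. Put $D_i'=\phi_i(D_i-P_0)$, and let $\lambda'_v$ be attached to $(A_i,D_i')$ over $K_{H'}$. By (2.6.2) and (5.1.1), for $P\in\Sigma$,
$$\lambda'_v(\phi_i(P-P_0))\le CH'w(v)+C|\tau_v(P_0)|+c(v)+C|\tau_v(P-P_0)|.$$
The first three terms are independent of $P$ and have integral $O(H')$. The last has integral $o(H')$ by (5.1.3). Thus Proposition 4.2 applies to $D_i'$, at the scale $H'$.

We claim that $(A_i,D_i')$ descends to $K^\circ$. If $\dim A_i\ge2$, this follows from Theorem 4.3. Otherwise $D'_i$ is a point of height $o(H')$, and it suffices that $A_i$ descend. That is clear for $\mathbb G_m$.

If $A_i$ is elliptic, its $j$-invariant is $S'$-integral, because $D_i$ is not exceptional. Were $h(j)\asymp H'$, Lemma 4.4 over $k'$ would put $\Sigma$ in $O(e^{\epsilon\#S})$ fibers of $\phi_i$, and $\Sigma$ would be thin. So $j\in K^\circ$, which proves the claim.

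The map $A\to\prod A_i$ has finite kernel. By rigidity its image, the isogenous group $A$, and the $\phi_i$ all descend to $K^\circ$. Hence $(A,D-P_0)$ descends to $K^\circ$.

If $H'\asymp H$, this contradicts Lemma 2.8(2), by (5.1.3).

If $H=o(H')$, then $(A,D)$ is already defined over $K^\circ$, and by rigidity the two $K^\circ$-structures on $A$ agree. The set $\{x:D-x=D-P_0\}$ is then finite and defined over $K^\circ$. So $P_0\in A(K^\circ)$, which gives $h^*(P_0)=o(H')$. This too is a contradiction. ∎

For the induction we need the subgroups in Theorem 0.3 to be rational and of bounded degree. The degree argument is that of [BZ].

**Lemma 5.2.** *Let $Z\subseteq A_{\bar k}$ be closed, with $(A,Z)$ of degree at most $\delta$. Then $Z\cap\Gamma$ is covered by at most $C^{1+r}$ translates $P_i+B_i\subseteq Z$, where $P_i\in\Gamma$ and $B_i$ is a semiabelian subvariety over $k$ of degree at most $C$. Here $C=C(\delta)$.*

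*Proof.* By the remarks at the start of §2, the components of $Z$ have bounded degree in the sense of Theorem 0.3, for a suitable polarization. Apply that theorem, and enlarge each translate to a maximal one, $x+B\subseteq Z$, with $x\in\Gamma$.

Let $Y$ be a component of $Z-x$ containing $B$. As long as $Y+b\ne Y$ for some $b\in B$, replace $Y$ by a component of $Y\cap(Y+b)$ containing $B$. After at most $g$ steps $Y$ is $B$-stable, and its degree is bounded by Bézout's theorem. By maximality, $B$ is the identity component of the stabilizer $\bigcap_{y\in Y}(Y-y)$.

Any intersection of closed sets of bounded degree is cut out by equations of bounded degree, and so has bounded degree. This applies to the stabilizer, and then to the intersection $B'$ of the conjugates of $B$ over $k$. The $k$-points of $x+B$ lie in $x+B'$, which is a union of boundedly many translates of the identity component of $B'$. ∎

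We now prove Theorem 0.2(b) by induction on $\dim A$, for all $\delta$ and $\epsilon$ at once. We may assume that there is an integral point. If every component of $D$ is exceptional, in particular if $D$ is empty, then $A$ itself is the only translate needed.

Otherwise, Proposition 5.1 and Lemma 5.2 cover the integral points by $C^{1+r}e^{\epsilon\#S/2}$ translates $P_i+B_i$, with $B_i\ne A$ defined over $k$ and of bounded degree. We may take each $P_i$ integral. Then $(D-P_i)\cap B_i$ is a divisor on $B_i$, possibly empty, of bounded degree.

The map $x\mapsto P_i+x$ extends to the Néron models. So an integral point $P\in P_i+B_i$ gives a point $P-P_i\in\Gamma\cap B_i(k)$ that is integral with respect to this divisor. The induction hypothesis, with $\epsilon/2$, completes the proof of (b).

Finally, every elliptic quotient of a semiabelian subvariety of $A$ is an isogeny factor of $A_0$. So (b) implies (a). ∎

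## References

[Ab] D. Abramovich, *Uniformity of stably integral points on elliptic curves*, Invent. Math. 127 (1997).

[AM] D. Abramovich and K. Matsuki, *Uniformity of stably integral points on principally polarized abelian varieties of dimension ≤ 2*, Israel J. Math. 121 (2001).

[AV] D. Allcock and J. Vaaler, *A Banach space determined by the Weil height*, Acta Arith. 136 (2009).

[Am] C. Amoyal, *Lang conjecture on the number of integral points for some families of elliptic curves*, arXiv:2612.06353.

[BIR] M. Baker, S. Ih and R. Rumely, *A finiteness property of torsion points*, Algebra Number Theory 2 (2008).

[B] E. Bombieri, *The Mordell conjecture revisited*, Ann. Scuola Norm. Sup. Pisa 17 (1990).

[BG] E. Bombieri and W. Gubler, *Heights in Diophantine Geometry*, Cambridge, 2006.

[BZ] E. Bombieri and U. Zannier, *Heights of algebraic points on subvarieties of abelian varieties*, Ann. Scuola Norm. Sup. Pisa 23 (1996).

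[BLR] S. Bosch, W. Lütkebohmert and M. Raynaud, *Néron Models*, Springer, 1990.

[Da] S. David, *Points de petite hauteur sur les courbes elliptiques*, J. Number Theory 64 (1997).

[dJLS] R. de Jong, N. Looper and F. Shokrieh, *Integral torsion points on abelian varieties over function fields*, arXiv:2601.19757.

[E] J.-H. Evertse, *An explicit version of Faltings' product theorem and an improvement of Roth's lemma*, Acta Arith. 73 (1995).

[ESS] J.-H. Evertse, H. P. Schlickewei and W. M. Schmidt, *Linear equations in variables which lie in a multiplicative group*, Ann. of Math. 155 (2002).

[F] G. Faltings, *Diophantine approximation on abelian varieties*, Ann. of Math. 133 (1991).

[GGK] Z. Gao, T. Ge and L. Kühne, *The uniform Mordell–Lang conjecture*, arXiv:2105.15085.

[HLY] Z. Han, W. Luo and J. Yu, *Uniform Mordell–Lang conjecture for semiabelian varieties*, arXiv:2609.17233.

[HS] M. Hindry and J. Silverman, *The canonical height and integral points on elliptic curves*, Invent. Math. 93 (1988).

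[Hu] N. Hultberg, *New gap principle for semiabelian varieties using globally valued fields*, arXiv:2601.04972.

[KM] F. Knudsen and D. Mumford, *The projectivity of the moduli space of stable curves I*, Math. Scand. 39 (1976).

[K] L. Kühne, *Points of small height on semiabelian varieties*, J. Eur. Math. Soc. 24 (2022).

[Si1] J. Silverman, *A quantitative version of Siegel's theorem*, J. Reine Angew. Math. 378 (1987).

[Si2] J. Silverman, *Advanced Topics in the Arithmetic of Elliptic Curves*, Springer, 1994.

[SUZ] L. Szpiro, E. Ullmo and S. Zhang, *Équirépartition des petits points*, Invent. Math. 127 (1997).

[V1] P. Vojta, *Integral points on subvarieties of semiabelian varieties, I*, Invent. Math. 126 (1996).

[V2] P. Vojta, *Integral points on subvarieties of semiabelian varieties, II*, Amer. J. Math. 121 (1999); arXiv:math/9808055.

[Z] S. Zhang, *Small points and adelic metrics*, J. Algebraic Geom. 4 (1995).
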